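# QUADRATIC TWISTS OF RANK THREE FOR ARBITRARY ELLIPTIC CURVES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Over a number field in which $-1$ is a sum of two squares, we show that every elliptic curve with $j$-invariant different from $0$ and $1728$ has infinitely many quadratic twists of rank at least $3$. We also show that every elliptic curve over $\mathbf Q$ has infinitely many quadratic twists whose analytic rank and Selmer coranks are at least $3$.

## 1. Introduction

Rubin and Silverberg [15] attached to an elliptic curve certain series whose convergence is governed by the largest rank among its quadratic twists. Here we ask how large a rank can be guaranteed when the curve is arbitrary. Since the work of Mestre [11] the answer has been $2$, and higher ranks have been reached only for special curves.

We raise the guarantee to $3$. Over fields such as $\mathbf Q(i)$ we construct three independent points. Over $\mathbf Q$ we construct two, and force the analytic rank and the Selmer coranks to be at least $3$. The third rational point over $\mathbf Q$ remains conditional in general, and we do not decide whether ranks are bounded.

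Let $K$ be a number field, let $f(x)=x^3+ax+b\in K[x]$ with $4a^3+27b^2\ne0$, and write $E$ for the curve $y^2=f(x)$. Thus $ab\ne0$ exactly when $j(E)\ne0,1728$. If $D$ is a non-zero element of a field containing $K$, write $E^{(D)}$ for $Dy^2=f(x)$. "Infinitely many twists" always refers to infinitely many classes $D\in K^\times/K^{\times2}$.

Our first result is proved in §§2–3.

**Theorem 1.**

(a) *Suppose $-1$ is a sum of two squares in $K$ and $j(E)\neq0,1728$. Then there is a non-constant square-free $g\in K[u]$, of degree at most $24$, such that $E^{(g)}(K(u))$ has rank at least $3$. Infinitely many twists of $E$ have rank at least $3$ over $K$.*

(b) *Let $K$ and $E$ be arbitrary. Let $S$ be a finite set of places of $K$, and let $d_v\in K_v^\times$ for $v\in S$. Then there are a non-constant square-free $g\in K[u]$ and $u_0\in K$ such that $g(u_0)\in d_vK_v^{\times2}$ for all $v\in S$, and $E^{(g)}(K(u))$ contains two points that are independent over $\operatorname{End}_K(E)$. Infinitely many twists $E^{(D)}$ with $D\in d_vK_v^{\times2}$ for all $v\in S$ have rank at least $2$ over $K$.*

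(c) *If $K$ contains a primitive $12$th root of unity, then every elliptic curve over $K$ has infinitely many twists of rank at least $3$.*

The hypothesis on $K$ in (a) holds, for instance, whenever $K$ contains $\sqrt{-d}$ for a positive square-free $d\not\equiv7\pmod 8$.

When $K=\mathbf Q$, let $w(E^{(D)})$ denote the root number, and define
$$N_r(x)=\#\{D\in\mathbf Z\text{ square-free}: |D|<x,\ \operatorname{rank}E^{(D)}(\mathbf Q)\ge r\},$$
$$N^-(x)=\#\{D\in\mathbf Z\text{ square-free}: |D|<x,\ \operatorname{rank}E^{(D)}(\mathbf Q)\ge 2,\ w(E^{(D)})=-1\}.$$
The next two results are proved in §4. The estimates are for large $x$, and the implied constants may depend on $E$ and on the exponent.

**Theorem 2.** *Suppose $K=\mathbf Q$.*

(a) *For every $E$ there is a $\delta>0$ such that $N^-(x)\gg x^\delta$. If $j(E)\ne0,1728$, any $\delta<1/7$ will do. If in addition $f$ has only one real root, any $\delta<1/6$ will do.*

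(b) *If $j(E)\ne0,1728$, then $N_2(x)\gg x^{1/6}/\log^2(x)$.*

(c) *If $j(E)\neq0,1728$ and $E$ has complex multiplication by an order in a field other than $\mathbf Q(\sqrt{-7})$, then $N_3(x)\gg x^{1/12}/\log^2(x)$.*

**Corollary 3.** *For every elliptic curve $E$ over $\mathbf Q$, with $\delta$ as in Theorem 2(a), there are $\gg x^\delta$ square-free $D$ with $|D|<x$ for which all of the following hold:*

(i) $\operatorname{ord}_{s=1}L(E^{(D)},s)\ge3$;

(ii) *the $p^\infty$-Selmer group of $E^{(D)}$ has corank at least $3$ for every prime $p$;*

(iii) *$\operatorname{rank}E^{(D)}(\mathbf Q)\ge3$, provided that the $p$-primary part of the Tate–Shafarevich group of $E^{(D)}$ is finite for at least one $p$.*

**Example 4.** If $i\in K$, then the twist in Theorem 1(a) can be taken to be the twist by
$$ab\left(16a^3u^4(u^4-1)^4+b^2(u^8+14u^4+1)^3\right).$$
For $f(x)=x^3+x+1$ and $u=2$ this gives $D=124244641$, and the three points come from the equalities
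$$f\!\left(-\tfrac{481}{225}\right)=-\frac{D}{15^6},\qquad f\!\left(-\tfrac{481}{400}\right)=-\frac{D}{20^6},\qquad f\!\left(\tfrac{481}{144}\right)=\frac{D}{12^6}.$$

For $j(E)\ne0,1728$, Mestre [11] found a polynomial of degree $14$ giving a twist of rank at least $2$. From it Stewart and Top [20], extending the work of Gouvêa and Mazur [2], obtained Theorem 2(b) with $1/7$ in place of $1/6$. According to [15], Mestre also has an unpublished construction of twists of rank at least $2$ when $j(E)=0$ or $1728$. Infinite families of twists of rank at least $3$ or $4$ were found for special curves in [20], [12], [16], [8] and [17]. Statements like Corollary 3 for special curves appear in [16, §5] and [13]. For non-CM curves, twists of rank at least $2$ with prescribed behavior at a large prime are constructed in [7].

## 2. Relating twists of $E$ to a conic

We begin with two lemmas on specialization.

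**Lemma 5.** *Let $Y$ be a smooth projective geometrically irreducible curve over $K$, and suppose $g\in K(Y)^\times$ is not a square in $\bar K(Y)$. Then for all but finitely many $y\in Y(K)$, the specialization map $E^{(g)}(K(Y))\to E^{(g(y))}(K)$ is defined and injective.*

*Proof.* The hypothesis says that $E^{(g)}$ is not a constant curve over $\bar K(Y)$. So this is Silverman's specialization theorem [18, Theorem C]. □

**Lemma 6.** *Suppose $g\in K(u)^\times$, and some point of $E^{(g)}(K(u))$ has non-constant $x$-coordinate. Then:*

(i) *up to a square factor, $g$ is a non-constant square-free polynomial;*

(ii) *if $u_0\in K$ is not a zero or pole of $g$, and $S$ is a finite set of places, then there are infinitely many twists with $D\in g(u_0)K_v^{\times2}$ for all $v\in S$ and $\operatorname{rank}E^{(D)}(K)\ge\operatorname{rank}E^{(g)}(K(u))$.*

*Proof.* If $g$ were a square in $\bar K(u)$, the given point would yield a non-constant map $\mathbf P^1\to E$. This proves (i).

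For (ii) we may assume $g$ is a square-free polynomial. There are infinitely many primes $\mathfrak p\notin S$ modulo which $g$ has a simple root. For each of them, weak approximation gives infinitely many $c\in K$ that are close to $u_0$ at all $v\in S$ and satisfy $\operatorname{ord}_{\mathfrak p}g(c)=1$. We may choose $c$ outside the exceptional set of Lemma 5. As $\mathfrak p$ varies, the values $D=g(c)$ lie in infinitely many square classes. □

From now until the end of this section, assume $ab\ne0$. Let $\alpha_1,\alpha_2,\alpha_3$ be non-zero elements of a field containing $K$, with
$$\alpha_1^2+\alpha_2^2+\alpha_3^2=0.\tag{1}$$
Define
$$s=\alpha_1^2\alpha_2^2+\alpha_1^2\alpha_3^2+\alpha_2^2\alpha_3^2,\qquad m=\alpha_1\alpha_2\alpha_3,\qquad G=ab\,(a^3m^4-b^2s^3).$$
Note that $G$ is a symmetric form of degree $12$ in the $\alpha_i$.

**Lemma 7.** *If $G\neq0$, then for $i=1,2,3$ the point*
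$$P_i=(x_i,y_i)=\left(-\frac{b\,s\,\alpha_i^2}{a\,m^2},\ \frac{\alpha_i^3}{a^2m^3}\right)$$
*lies on $E^{(G)}$.*

*Proof.* By (1), the $\alpha_i^2$ are the roots of $T^3+sT-m^2$. Hence
$$ax_i+b=\frac{b(m^2-s\alpha_i^2)}{m^2}=\frac{b\,\alpha_i^6}{m^2},$$
and therefore
$$f(x_i)=\alpha_i^6\left(\frac b{m^2}-\frac{b^3s^3}{a^3m^6}\right)=G\,\frac{\alpha_i^6}{a^4m^6}=Gy_i^2.\qquad\square$$

Mestre's construction [11] amounts to using two solutions of an equation $x^3=\lambda(ax+b)$. Lemma 7 uses all three.

Let $L=K(\alpha_1,\alpha_2)$ be the function field of the conic (1), normalized by $\alpha_3=1$. We do not assume that the conic has a $K$-point. In $L$ we have
$$m=\alpha_1\alpha_2,\qquad s=m^2-1,\qquad G=ab\left(a^3m^4-b^2(m^2-1)^3\right).\tag{2}$$
Since $m$ is non-constant, $G\ne0$.

**Proposition 8.** *The points $P_1,P_2,P_3\in E^{(G)}(L)$ have non-constant $x$-coordinates and are independent over $\operatorname{End}_K(E)$.*

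*Proof.* By (2), $x_3=-b(m^2-1)/(am^2)$ is non-constant. The $x_i$ are homogeneous of degree $0$ in $\alpha_1,\alpha_2,\alpha_3$ and are permuted by automorphisms of the conic, so all three are non-constant. Torsion points of $E^{(G)}$ have constant $x$-coordinates, so each $P_i$ has infinite order.

The sign changes $(\alpha_1,\alpha_2)\mapsto(\epsilon_1\alpha_1,\epsilon_2\alpha_2)$ form a group of four $K$-automorphisms of $L$. They fix $G$, so they act on $E^{(G)}(L)\otimes\mathbf Q$, and this action is linear over the field $\operatorname{End}_K(E)\otimes\mathbf Q$. They also fix each $x_i$, while
$$a^2y_1=\alpha_2^{-3},\qquad a^2y_2=\alpha_1^{-3},\qquad a^2y_3=(\alpha_1\alpha_2)^{-3}.$$
Thus $P_1,P_2,P_3$ are non-zero eigenvectors for the three distinct characters $\epsilon_2$, $\epsilon_1$, $\epsilon_1\epsilon_2$. Hence they are independent. □

*Proof of Theorem 1(a).* The hypothesis on $K$ says that the conic (1) has a $K$-point. It is therefore parametrized by polynomials $\alpha_i(u)\in K[u]$ of degree at most $2$, and $L=K(u)$. Substituting these polynomials in the form $G$ gives a polynomial of degree at most $24$, which differs from the element (2) by the square $\alpha_3(u)^{12}$. Now apply Proposition 8 and Lemma 6. □

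Example 4 is the case $(\alpha_1,\alpha_2,\alpha_3)=(2u,\,1-u^2,\,i(1+u^2))$.

Even when $L$ is not rational, it has rational subfields of index $2$. Define
$$g_1(u)=ab\left(4a^3(u^2+1)^4-b^2(u^2-1)^3(u^2+3)^3\right),$$
$$g_2(u)=-ab\,(u^2+1)\left(a^3u^4(u^2+1)^2+b^2(u^4+u^2+1)^3\right).$$
The polynomial $g_2$ is Mestre's.

**Proposition 9.**

(i) *For $n=1,2$, the group $E^{(g_n)}(K(u))$ has rank at least $2$ and contains a point with non-constant $x$-coordinate.*

(ii) *Suppose $K=\mathbf Q$. If $4a^3+27b^2>0$ then $g_1$ takes both signs on $\mathbf R$. If $4a^3+27b^2<0$ then $g_2$ does.*

*Proof.* Let $u=\alpha_1+\alpha_2\in L$. Then $m=(u^2+1)/2$, so $K(u)$ is the fixed field of the involution that exchanges $\alpha_1$ and $\alpha_2$. By (2), $64G=g_1(u)$. The involution exchanges $P_1$ and $P_2$ and fixes $P_3$. Hence $P_1+P_2$ and $P_3$ are defined over $K(u)$, and they are independent by Proposition 8.

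Now let $u=\alpha_1$ instead. Then $\alpha_2^2=-(u^2+1)$, and (2) gives $\alpha_2^2G=g_2(u)$. The isomorphism $(x,y)\mapsto(x,y/\alpha_2)$ from $E^{(G)}$ to $E^{(g_2)}$ takes $P_1$ and $P_3$ to points defined over $K(u)$. This proves (i).

The polynomial $g_1/(ab)$ takes the value $4a^3+27b^2$ at $u=0$ and is negative for large $u$. The last factor of $g_2$ takes the value $b^2$ at $u=0$ and the value $4a^3+27b^2$ at $u=1$. This proves (ii). □

**Proposition 10.** *Under the hypotheses of Theorem 2(c), there is a non-constant square-free $g\in\mathbf Q[u]$ of degree at most $24$ such that $E^{(g)}(\mathbf Q(u))$ has rank at least $3$.*

*Proof.* The field of complex multiplication is $k=\mathbf Q(\sqrt{-d})$ with $d\in\{1,2,3,11,19,43,67,163\}$. Each of these has the form $d=p^2+2q^2$, with $(p,q)$ respectively equal to
$$(1,0),\ (0,1),\ (1,1),\ (3,1),\ (1,3),\ (5,3),\ (7,3),\ (1,9).$$
So the conic $2X^2-2dY^2+Z^2=0$ has the rational point $(p,1,2q)$. Parametrize it by $X,Y,Z\in\mathbf Q[u]$ of degree at most $2$. Then
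$$\alpha_1=X+Y\sqrt{-d},\qquad\alpha_2=X-Y\sqrt{-d},\qquad\alpha_3=Z$$
parametrize (1) over $k$. Since the form $G$ is symmetric, its value at these polynomials lies in $\mathbf Q[u]$. Let $g$ be the square-free part of that value. It is non-constant by Proposition 8 and Lemma 6(i), applied over $k$.

Since $\operatorname{End}_k(E)$ has rank $2$, Proposition 8 gives
$$6\le\operatorname{rank}E^{(g)}(k(u))=\operatorname{rank}E^{(g)}(\mathbf Q(u))+\operatorname{rank}E^{(-dg)}(\mathbf Q(u)).$$
A non-zero endomorphism of $E$ in $\mathbf Z\sqrt{-d}$ is negated by complex conjugation, so it defines a $\mathbf Q$-isogeny $E\to E^{(-d)}$. Hence the two ranks on the right are equal. □

## 3. Relating twists of $E$ to a pencil of cubics

In this section $a$ or $b$ may be zero. It is easy to find a twist with prescribed local behavior and one point $P$. We will move the dependent pair $(P,kP)$ along a curve of genus one until it becomes independent, while keeping it close to its starting point at the places in $S$.

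The pencil of cubics below appears in the work of Kuwata and Wang [9] and Gvirtz [4]. Moving points along the fibers of such a pencil is a familiar method in density questions; see [5] and [21].

Let $\Gamma_t$ be the projective plane cubic with affine equation
$$f(x_2)=t^2f(x_1).$$
Let $T$ be the finite set consisting of $0$ and those $t$ for which $t^2=f(c')/f(c)$ for some zeros $c,c'$ of $f'$. If $t\notin T$, then $\Gamma_t$ has no affine singular point and meets the line at infinity in three distinct points, so it is smooth. Define the surface
$$V=\{(x_1,x_2,t): f(x_2)=t^2f(x_1),\ f(x_1)\ne0,\ t\notin T\}.$$
To a point $R=(x_1,x_2,t)$ of $V$ we attach the twist $D(R)=f(x_1)$ and the points
$$P(R)=(x_1,1),\qquad Q(R)=(x_2,t)$$
of $E^{(D(R))}$.

**Lemma 11.** *Suppose $t\in K-T$. Then all but finitely many $R\in\Gamma_t(K)$ lie in $V$ and have the property that $P(R)$ and $Q(R)$ are independent over $\operatorname{End}_K(E)$.*

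*Proof.* If $e$ is a root of $f$, then $f'(e)\ne0$, so $f(x_1)$ has a simple zero at the point $(e,e)$ of $\Gamma_t$. Thus $f(x_1)$ is not a square in $\bar K(\Gamma_t)$. By Lemma 5, it suffices to prove independence at the generic point of $\Gamma_t$.

Let $C$ be the double cover $z^2=f(x_1)$ of $\Gamma_t$. The two generic points correspond to the maps $\varphi_1=(x_1,z)$ and $\varphi_2=(x_2,tz)$ from $C$ to $E$. Let $\omega=dx/y$. Since $f'(x_2)\,dx_2=t^2f'(x_1)\,dx_1$, we have
$$\frac{\varphi_2^*\omega}{\varphi_1^*\omega}=\frac{t\,f'(x_1)}{f'(x_2)}.$$
This function is non-constant, because an irreducible cubic does not lie in a conic.

Suppose $\psi_1\varphi_1+\psi_2\varphi_2=0$ with $\psi_i\in\operatorname{End}_K(E)$, and write $\psi_i^*\omega=c_i\omega$. Then $c_1\varphi_1^*\omega+c_2\varphi_2^*\omega=0$. Hence $c_1=c_2=0$, and so $\psi_1=\psi_2=0$. □

If $R$ is a point on a smooth fiber $\Gamma_t$, and $H$ is a line section, define
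$$\theta(R)=[3R-H]\in\operatorname{Pic}^0(\Gamma_t).$$
For $k\ge2$, write multiplication by $k$ on $E$ as $(x,y)\mapsto(\xi_k(x),\eta_k(x)y)$, and let
$$R_k(u)=(u,\xi_k(u),\eta_k(u)).$$
The function $\eta_k$ is non-constant, because $y\circ[k]$ has poles at the non-zero $k$-torsion points. Hence $R_k\in V(K(u))$.

**Lemma 12.** *There is a $k\ge2$ such that for all but finitely many $c\in K$, the point $R_k(c)$ lies in $V(K)$ and $\theta(R_k(c))$ has infinite order.*

*Proof.* By Merel's theorem [10], there is an integer $M\geq1$ that kills the $K$-rational torsion of every elliptic curve over $K$. The set
$$Z=\{R\in V:M\theta(R)=0\}$$
is the inverse image of the zero section under a morphism to the relative Jacobian, so it is closed. It meets each fiber in a finite set, so $\dim Z\le1$.

The irreducible curves parametrized by the $R_k$ are distinct, since $\deg\xi_k=k^2$. Choose $k$ so that its curve is not contained in $Z$. Then $R_k(c)\in V-Z$ for all but finitely many $c$. □

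*Proof of Theorem 1(b).* Take $k$ as in Lemma 12. If $c\in K_v$ is sufficiently large, then $f(c)\in cK_v^{\times2}$. By weak approximation, there are infinitely many $c\in K$ with $f(c)\in d_vK_v^{\times2}$ for all $v\in S$. Choose one of them, $u_0$, for which the conclusion of Lemma 12 holds.

Let $R=R_k(u_0)$, let $\Gamma$ be the fiber containing $R$, and let $J$ be its Jacobian. Using the action of $J$ on $\Gamma$, define
$$R^{(n)}=R+n\,\theta(R)\in\Gamma(K)\qquad(n\ge1).$$
These points are distinct. The group $\prod_{v\in S}J(K_v)$ is compact, so every neighborhood of its identity contains $n\theta(R)$ for infinitely many $n$. The square class of $f(x_1)$ is constant near $R$ in each $\Gamma(K_v)$. By Lemma 11, we can therefore fix $n$ so that $R^{(n)}\in V(K)$, the points $P(R^{(n)})$ and $Q(R^{(n)})$ are independent over $\operatorname{End}_K(E)$, and
$$D(R^{(n)})\in d_vK_v^{\times2}\quad\text{for all }v\in S.\tag{3}$$

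Now carry out the same construction over the local ring $\mathcal O$ of $K[u]$ at $u_0$. The cubic $\Gamma_{\eta_k(u)}$ is smooth and proper over $\mathcal O$. Hence
$$\mathcal R=R_k+n\,\theta(R_k)$$
is an $\mathcal O$-point of this cubic, and it specializes to $R^{(n)}$ at $u_0$. In particular $\mathcal R\in V(\mathcal O)$.

Let $g=D(\mathcal R)\in\mathcal O^\times$. By (3), $g(u_0)$ lies in the required local classes. The points $P(\mathcal R),Q(\mathcal R)\in E^{(g)}(K(u))$ are independent over $\operatorname{End}_K(E)$, because their specializations are. Their $x$-coordinates satisfy $f(x_2)/f(x_1)=\eta_k(u)^2$, so at least one of them is non-constant. Lemma 6 now allows us to replace $g$ by a non-constant square-free polynomial, without changing the square class of $g(u_0)$, and gives the last assertion. □

*Proof of Theorem 1(c).* If $j(E)\ne0,1728$, apply (a). Otherwise $\operatorname{End}_K(E)$ has rank $2$, since $K$ contains $\sqrt{-1}$ and $\sqrt{-3}$. Then the twist constructed in (b) has rank at least $4$ over $K(u)$, and Lemma 6 applies. □

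## 4. Relating ranks and root numbers

Suppose now that $K=\mathbf Q$. Let $S$ consist of $\infty$, $2$, and the primes of bad reduction of $E$. The next lemma is standard, and its use together with a polynomial that changes sign is due to Rohrlich [14].

**Lemma 13.** *The root number $w(E^{(D)})$ depends only on the classes of $D$ in $\mathbf Q_v^\times/\mathbf Q_v^{\times2}$ for $v\in S$. It changes sign if the class at $\infty$ is changed and the other classes are kept fixed.*

*Proof.* Write $(\ ,\ )_v$ for the Hilbert symbol. At a prime $p\notin S$ the local root number is $w_p(E^{(D)})=(-1,D)_p$ (see [14]). By the product formula,
$$w(E^{(D)})=\prod_{v\in S}w_v(E^{(D)})\,(-1,D)_v.$$
Each factor depends only on the square class of $D$ at $v$, and the factor at $\infty$ is $-\operatorname{sign}(D)$. □

**Proposition 14.** *Suppose $g\in\mathbf Q[u]$ is non-constant and square-free of degree at most $2k$, and $E^{(g)}(\mathbf Q(u))$ has rank at least $2$. Suppose also that one of the following holds:*

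(i) *$w(E^{(g(c))})=-1$ for some $c\in\mathbf Q$ with $g(c)\ne0$;*

(ii) *$g$ takes both signs on $\mathbf R$.*

*Then $N^-(x)\gg x^{1/k-\varepsilon}$ for every $\varepsilon>0$.*

*Proof.* If (ii) holds, weak approximation gives $c,c'\in\mathbf Q$ such that $g(c)$ and $g(c')$ have opposite signs and lie in the same square class at every finite $v\in S$. By Lemma 13, (i) holds for one of them. So assume (i).

By Lemma 13, there is a neighborhood $U$ of $c$ in $\prod_{v\in S}\mathbf Q_v$ such that $w(E^{(g(u))})=-1$ for all $u\in U\cap\mathbf Q$. There are $\gg B^2$ rational numbers $u\in U$ with numerator and denominator at most $B$ in absolute value. For each of them, the square-free part $D$ of $g(u)$ satisfies $|D|\ll B^{2k}$. By Lemma 5, all but finitely many give a twist of rank at least $2$.

It remains to bound how often each $D$ occurs. Let $C_D$ be the smooth projective curve $Dz^2=g(u)$, and let $J_D$ be its Jacobian. The group $E^{(g)}(\mathbf Q(u))$ modulo torsion embeds in $\operatorname{Hom}_{\mathbf Q}(J_1,E)$, whose rank is at most $\dim J_1$. So $C_D$ has genus at least $2$. Silverman [19] proved that for the twists of a fixed curve of genus at least $2$,
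$$\#C_D(\mathbf Q)\ll7^{\operatorname{rank}J_D(\mathbf Q)}.$$
The Galois module $J_D[2]$ does not depend on $D$, and $J_D$ has good reduction outside a fixed finite set and the primes dividing $D$. Thus $2$-descent gives $\operatorname{rank}J_D(\mathbf Q)\ll1+\nu(D)$, where $\nu(D)$ is the number of prime factors of $D$. It follows that each $D$ occurs $\ll_\varepsilon|D|^\varepsilon$ times. Now take $B$ to be a small constant multiple of $x^{1/2k}$. □

*Proof of Theorem 2.* By Lemma 13, some choice of square classes at the places in $S$ forces the root number to be $-1$. Apply Theorem 1(b) with these classes. The resulting polynomial satisfies Proposition 14(i), which proves the first assertion of (a).

If $ab\ne0$, then by Proposition 9 the square-free part of $g_1$ or of $g_2$ satisfies Proposition 14(ii), with $k=6$ or $k=7$ respectively. The first case occurs when $4a^3+27b^2>0$, that is, when $f$ has only one real root. This completes (a).

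For (b) and (c) we use a consequence of [20, Theorem 2], stated in [16, Theorem 5.1(i)]: if $g\in\mathbf Q[u]$ is non-constant and square-free of degree at most $2k$, and $E^{(g)}(\mathbf Q(u))$ has rank at least $r$, then $N_r(x)\gg x^{1/k}/\log^2(x)$. Applying this to the square-free part of $g_1$ gives (b). Applying it to the polynomial of Proposition 10 gives (c). □

*Proof of Corollary 3.* Suppose $D$ is counted by $N^-(x)$. The analytic rank of $E^{(D)}$ is odd. If it were $1$, then by modularity and the theorems of Gross–Zagier [3] and Kolyvagin [6], the group $E^{(D)}(\mathbf Q)$ would have rank $1$. This proves (i).

For every elliptic curve over $\mathbf Q$ and every $p$, the corank of the $p^\infty$-Selmer group is odd exactly when the root number is $-1$ [1, Theorem 1.4]. Here the corank is at least $2$, so (ii) follows. If the $p$-primary part of the Tate–Shafarevich group is finite, then the corank equals the rank, which gives (iii). □

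## 5. Additional remarks

**Remark 15.** The proof of the main theorem of [15] needs, in the case $k=1$, a twist of rank at least $2$. When $j(E)=0$ or $1728$ it refers to unpublished work for this. Theorem 1(b) supplies a proof.

**Remark 16.** Combining our results with [15, Theorem 1], the series $S_E(j,k)$, $R_E(j,k)$ and $Q_E(j,k)$ of that paper diverge for $0<j\le3/2$ and $k\ge1$ in two cases. The first is that $E$ is one of the curves in Theorem 2(c). The second is that $E$ is arbitrary and the finiteness hypothesis in Corollary 3(iii) holds for a single twist counted by $N^-(x)$.

**Remark 17.** The proofs of Lemma 7 and Proposition 8 give three $\mathbf Z$-independent points over any field of characteristic different from $2$ and $3$. In positive characteristic the conic (1) always has a rational point. So in characteristic at least $5$, every elliptic curve with $j(E)\neq0,1728$ has a non-constant twist of rank at least $3$ over $K(u)$.

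**Remark 18.** The only reason that §2 does not give rank $3$ for a general curve over $\mathbf Q$ is that the conic (1) has no rational point. We do not know an unconditional proof that every elliptic curve over $\mathbf Q$ has a twist of Mordell–Weil rank at least $3$.
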